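\documentclass[12pt,a4paper]{article}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\title{Seiberg--Witten geography in dimension $4$.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent
{\bf Abstract.}
We show that a closed smooth $4$-manifold without $1$-handles which has
$b^+>1$ and a non-zero Seiberg--Witten invariant satisfies the
Bogomolov--Miyaoka--Yau inequality. No complex or symplectic structure is
assumed.

\section{Introduction}

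By Noether's formula, the Chern numbers of a closed almost complex
$4$-manifold satisfy $c_1^2+c_2\equiv 0\ (\mathrm{mod}\ 12)$. In
dimensions $6$ and $8$, Halic \cite{ha} and Pasquotto \cite{pa} showed that
a symplectic form imposes nothing on the Chern numbers beyond congruences of
this kind. Dimension $4$ is different, because a symplectic manifold with
$b^+>1$ has a non-zero Seiberg--Witten invariant \cite{ta94}. The numbers
\[
c_1^2=2\chi+3\sigma,\qquad c_2=\chi
\]
make sense for every closed oriented $4$-manifold, so one may ask which
pairs are compatible with such an invariant. For complex surfaces of general
type the upper boundary is the Bogomolov--Miyaoka--Yau inequality
$c_1^2\leq 3c_2$. Fintushel and Stern conjectured it for simply connected
symplectic manifolds (see \cite{fhp}). Feehan and Leness conjecture it for
all smooth manifolds with $b^+>1$ and a Seiberg--Witten basic class
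\cite[Conjecture 1]{fl}.

Our result is the following.

\begin{thm}\label{main}
Let $X$ be a closed, connected, oriented, smooth $4$-manifold with $b^+>1$
which has a handle decomposition without $1$-handles. If the Seiberg--Witten
invariant of $X$ is not identically zero, then
\[
c_1^2(X)\leq 3c_2(X).
\]
The inequality is strict if $\chi(X)$ is even.
\end{thm}

The inequality says that $b^-\geq (b^+-1)/2$. Under the same hypothesis on
handles, the bound $b^-\geq 1$ was proved by Hom and Lidman \cite{hl} for
symplectic manifolds, and by Yasui \cite{ya} for manifolds with a non-zero
invariant. The constant $3$ cannot be improved (Section \ref{sharp}). We do
not prove the conjectures for manifolds which need $1$-handles.

Feehan and Leness approach the problem through anti-self-dual connections.
We use instead the $\mathrm{PU}(2,1)$ form of the Kapustin--Witten equations
\cite{kw}, which generalise the equations behind Simpson's proof of the
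inequality for K\"ahler surfaces \cite{si}. They have no solution if
$c_1^2\geq 3c_2$. Their moduli spaces are in general not compact
(cf.\ \cite{ta13}), and we cure this by Witten's deformation \cite{wi} with
a Morse function. After adding a large perturbation in the manner of Taubes
\cite{ta94}, we deform the equations to a system with a circle action and
show that the number of solutions is, up to sign, the square of a
Seiberg--Witten invariant. The use of circle actions on spaces of
non-abelian monopoles goes back to Pidstrigach and Tyurin \cite{pt}. Our
localisation argument is arranged so that no gluing theory is needed.

\section{The four-dimensional case.}

\subsection{Basic classes.}

Let $X$ be as in Theorem \ref{main}. It is simply connected, so spin$^c$
structures correspond to characteristic classes $a\in H^2(X;\mathbb{Z})$.
We recall the following from \cite{mo}. For a generic perturbation, the
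Seiberg--Witten moduli space $M_a$ is a closed oriented manifold of
dimension
\[
d(a)=(a^2-2\chi-3\sigma)/4 .
\]
It lies in a space of irreducible configurations with the weak homotopy type
of $\mathbb{CP}^\infty$. The invariant $\SW(a)$ is the value on $[M_a]$ of
the appropriate power of the generator of $H^2(\mathbb{CP}^\infty)$. In
particular, $M_a$ is null-homologous if $\SW(a)=0$. The \emph{basic
classes}, those with $\SW(a)\neq 0$, are finite in number, and their
existence forces $b^+$ to be odd. Hence $\chi$ is even exactly when $b^-$ is
odd. We shall prove:

\begin{thm}\label{odd}
If $X$ is as in Theorem {\rm\ref{main}} and $b^-$ is odd, then
$3\sigma<\chi$.
\end{thm}

\subsection{Behaviour under blow-up.}

Theorem \ref{odd} implies Theorem \ref{main}. Indeed, suppose $b^-$ is even.
Then $X\#\overline{\mathbb{CP}^2}$ has no $1$-handles, has odd $b^-$, and
has a basic class by the blow-up formula \cite{fs}. Therefore
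$3(\sigma-1)<\chi+1$. Since $3\sigma-\chi=4\sigma-2(1+b^+)$ is divisible by
$4$, this gives $3\sigma\leq\chi$.

From here to the end of Section \ref{count} we assume that $b^-$ is odd and
$3\sigma\geq\chi$, and we look for a contradiction.

\subsection{The bundles.}\label{bundles}

Fix a Riemannian metric and a harmonic self-dual form $\omega\neq 0$. By
unique continuation, $\omega$ is non-zero almost everywhere.

The bundle $\Lambda^-$ has $w_2=w_2(X)$ and
$p_1=3\sigma-2\chi\equiv\sigma\ (\mathrm{mod}\ 8)$. As the intersection form
is indefinite, there is a characteristic class $y$ with $y^2=3\sigma-2\chi$.
By the Dold--Whitney classification, $\Lambda^-$ is then the sum of a
trivial real line bundle and the complex line bundle with first Chern class
$y$. This splits the local spinor bundle $S^-$ into two lines. Splitting the
second factor in $\Lambda^1_{\mathbb{C}}=S^+\otimes S^-$ and in
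$(\Lambda^-\oplus\Lambda^0)_{\mathbb{C}}=S^-\otimes S^-$, we obtain
\begin{equation}\label{split}
\Lambda^1_{\mathbb{C}}=S'_+\oplus S''_+,\qquad
(\Lambda^-\oplus\Lambda^0)_{\mathbb{C}}=S'_-\oplus S''_- ,
\end{equation}
where $S'_\pm$ and $S''_\pm$ are the spinor bundles of the spin$^c$
structures $y$ and $-y$.

Let $K$ be a vertex of the convex hull of the basic classes, and put
$d=d(K)$, a non-negative even integer. For $k\geq 0$ let $W_k$ be the
Hermitian bundle of rank two with
\[
c_1(W_k)=K,\qquad c_2(W_k)=\chi+d-k .
\]
Since $(K^2-y^2)/4=\chi+d$, the bundle $W_0$ is the sum of the line bundles
with classes $(K-y)/2$ and $(K+y)/2$. Our assumption gives
\begin{equation}\label{violate}
3c_2(W_k)-c_1(W_k)^2=\chi-3\sigma-d-3k\leq 0 .
\end{equation}

\section{Building blocks.}

\subsection{Integral identities.}

Let $W$ be one of the $W_k$. A \emph{configuration} $(A,\phi)$ consists of a
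unitary connection $A$ on $W$, with curvature $F$, and a $W$-valued $1$-form
$\phi$. Configurations are of Sobolev class $L^5_1$, hence continuous, and
gauge transformations are of class $L^5_2$. Integral identities extend from
smooth configurations by continuity. We write $\|\cdot\|$ for the $L^2$ norm.

In an orthonormal coframe let $\phi=\sum\phi_je^j$, and put
\[
\phi\wedge\phi^*=\sum\phi_i\phi_j^*\,e^i\wedge e^j,\qquad
\mu=\mu(\phi)=(\phi\wedge\phi^*)^+,\qquad H=\sum\phi_j\phi_j^* .
\]
The first two are $2$-forms with values in $\mathfrak{u}(W)$, which carries
the inner product $\la\xi,\xi'\ra=-\tr\xi\xi'$. For $s\in[0,1]$ let
$\kappa_s(\xi)=\xi+s(\tr\xi)1$, and let $\kappa=\kappa_1$. Then
$\la\kappa_s\xi,\xi\ra\geq|\xi|^2$. Finally, set
\[
D_A\phi=(\sqrt2\,d_A^-\phi,\ d_A^*\phi).
\]
Integration by parts gives
\begin{align}
\|d_A\phi\|^2+\|d_A^*\phi\|^2
 &=\int|\nabla\phi|^2+\Ric(\phi,\phi)-\la F,\phi\wedge\phi^*\ra,
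 \label{hodge}\\
\|d_A^+\phi\|^2-\|d_A^-\phi\|^2
 &=-\int\tr(F\wedge\phi\wedge\phi^*),\label{stokes}
\end{align}
and their difference is
\begin{equation}\label{dirac}
\|D_A\phi\|^2=\int|\nabla\phi|^2+\Ric(\phi,\phi)-2\la F^+,\mu\ra .
\end{equation}

Put $G=F+\kappa(\phi\wedge\phi^*)$. The pair $(G,d_A\phi)$ is the curvature
of the $\mathrm{PU}(2,1)$-connection which $(A,\phi)$ defines on
$W\oplus\mathbb{C}$. We measure $G$ with the positive definite form
\[
(\xi,\xi')_\kappa=\la\kappa^{-1}\xi,\xi'\ra
=-\tr\xi\xi'+\tfrac13\tr\xi\,\tr\xi' .
\]

\begin{lemma}\label{cw}
Every configuration satisfies
\[
\|G^-\|_\kappa^2+2\|d_A^+\phi\|^2=\|G^+\|_\kappa^2+2\|d_A^-\phi\|^2
+\tfrac{8\pi^2}{3}\bigl(3c_2(W)-c_1(W)^2\bigr).
\]
\end{lemma}

\begin{proof}
Expand $\|G^+\|^2_\kappa-\|G^-\|^2_\kappa=\int(G\wedge G)_\kappa$. By
Chern--Weil theory, the term quadratic in $F$ is
$-8\pi^2(c_2-c_1^2/3)$. The mixed term is twice \eqref{stokes}. With
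$B=\phi\wedge\phi^*$, the last term is $-\tr(B\wedge B)-\tr B\wedge\tr B$.
It vanishes, because $\tr B=-\phi^*\wedge\phi$ and
$\tr(B\wedge B)=-(\phi^*\wedge\phi)^2$.
\end{proof}

\subsection{The Morse function.}

\begin{lemma}\label{witten}
There is a smooth function $f$ on $X$ such that every configuration
satisfies
\[
\int e^{-2f}|\phi|^2\leq\int e^{-2f}\Bigl(|d_A\phi|^2
+|d_A^*\phi+2\phi(\nabla f)|^2+\la F,\phi\wedge\phi^*\ra\Bigr).
\]
\end{lemma}

\begin{proof}
For any $f$, put $\psi=e^{-f}\phi$. The first two terms on the right are
\[
\|d_A\psi+df\wedge\psi\|^2+\|d_A^*\psi+\psi(\nabla f)\|^2 .
\]
Expand, integrate the cross terms by parts and apply \eqref{hodge} to
$\psi$. The whole right-hand side becomes
\[
\int|\nabla\psi|^2+(\Ric+2\Hess f)(\psi,\psi)
+\bigl(|df|^2-\tr\Hess f\bigr)|\psi|^2 .
\]
For any vector field $V$, expanding
$\|\nabla\psi+V^\flat\otimes\psi\|^2\geq0$ gives
$\|\nabla\psi\|^2\geq\int(\operatorname{div}V-|V|^2)|\psi|^2$.

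Let $f_0$ be a Morse function without critical points of index $1$, and let
$\lambda_1\leq\dots\leq\lambda_4$ be the eigenvalues of $\Hess f_0$. Taking
$f=Tf_0$ and $V=TV_0$, it suffices to arrange that
\begin{equation}\label{potential}
T^2\bigl(|df_0|^2-|V_0|^2\bigr)
+T\Bigl(\operatorname{div}V_0-\sum\lambda_j+2\lambda_1\Bigr)\geq1+|\Ric| .
\end{equation}
Near each critical point choose normal coordinates which diagonalise the
Hessian, and put $V_0=(1-\delta)\sum|\lambda_j|x_j\partial_j$, with the
$\lambda_j$ evaluated at that point. Cut $V_0$ off in small balls, so that
$|V_0|<|df_0|$ away from the critical points.

For $\delta=0$, the value of the second bracket at a critical point is
$2\lambda_1$ if the index is $0$. Otherwise it is twice the sum of the
$|\lambda_j|$ with $j\geq2$ and $\lambda_j<0$. This is positive because the
index is not $1$, and it stays positive for small $\delta>0$. So
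\eqref{potential} holds for large $T$: near the critical points because of
the second term, and elsewhere because of the first.
\end{proof}

Fix such an $f$ and put $D^f_A\phi=D_A\phi+(0,2\phi(\nabla f))$.

\begin{prop}\label{apriori}
There is a constant $C$ such that every configuration on every $W_k$
satisfies
\[
\|\phi\|+\|F\|\leq C\bigl(\|G^+\|+\|D^f_A\phi\|\bigr).
\]
\end{prop}

\begin{proof}
By Lemma \ref{cw} and \eqref{violate}, the right-hand side bounds $\|G\|$
and $\|d_A\phi\|$. Since $F=G-\kappa(\phi\wedge\phi^*)$, we have
$\la F,\phi\wedge\phi^*\ra\leq\frac12|G|^2-\frac12|\phi\wedge\phi^*|^2$.
Lemma \ref{witten} now bounds $\|\phi\|$ and $\|\phi\wedge\phi^*\|$, and
hence also $\|F\|$.
\end{proof}

\subsection{The quadratic term.}

Write $\phi=\phi'+\phi''$ according to \eqref{split}. The map $\mu$
contracts the $S^-$ indices of $\phi$ and $\phi^*$, so
$\mu(\phi)=\mu(\phi')+\mu(\phi'')$. We denote by $\phi'\wedge\phi''$ the
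section of $S'_+\otimes S''_+\otimes\det W$ obtained by taking the exterior
product in $W$. Let $m=\la i\mu,\omega\ra$, a Hermitian endomorphism of $W$,
and let $\adj H=|\phi|^2-H$ be the adjugate of $H$.

\begin{lemma}\label{algebra}
At every point, $\tr(m\adj H)\leq C|\mu|^2$. At a point where
$\phi'\wedge\phi''=0$, the endomorphism $m$ has at most one positive
eigenvalue.
\end{lemma}

\begin{proof}
Choose an orthogonal complex structure at the point whose K\"ahler form
$\omega_J$ satisfies $\omega=c\,\omega_J$ with $c\geq0$. In a unitary
coframe write $\phi=\sum\alpha_j\theta^j+\beta_j\bar\theta^j$, and regard
$\alpha$ and $\beta$ as $2\times2$ matrices with columns $\alpha_j$ and
$\beta_j$. Then
\[
H=\alpha\alpha^*+\beta\beta^*,\qquad m=c(\alpha\alpha^*-\beta\beta^*),\qquad
|\mu|^2=\tfrac12|\alpha\alpha^*-\beta\beta^*|^2+2|\hat\beta\alpha^*|^2,
\]
where $\hat\beta$ has columns $-\beta_2,\beta_1$. It follows that
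$\tr(m\adj H)=2c(|\det\alpha|^2-|\det\beta|^2)$.

We claim that $|\det\alpha|\leq C|\mu|$. Multiplying $\hat\beta\alpha^*$ by
$\adj\alpha^*$ gives $|\det\alpha|\,|\beta|\leq|\hat\beta\alpha^*|\,|\alpha|$,
which settles the case $|\beta|\geq|\alpha|/2$. In the other case
$|\det\alpha|\leq|\alpha|^2/2\leq\frac23\tr(\alpha\alpha^*-\beta\beta^*)$.

If $\phi'\wedge\phi''=0$, then $\phi'=0$, or $\phi''=0$, or all values of
$\phi$ lie in one line. Each of $S'_+$ and $S''_+$ is the sum of a line in
$\Lambda^{1,0}$ and a line in $\Lambda^{0,1}$. So in all three cases
$\alpha$ has rank at most one, and $m\leq c\,\alpha\alpha^*$.
\end{proof}

\subsection{Large perturbations.}

For $r\geq0$ put $\nu=\mu+ir\omega\,1$. We consider configurations on any
$W_k$ which, for some $s\in[0,1]$, satisfy almost everywhere
\begin{equation}\label{approx}
|F^++\kappa_s\nu|\leq C_0,\qquad |D_A\phi|\leq C_0(|\phi|+1).
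\end{equation}
Below, $C$ denotes constants which may depend on $C_0$ but not on $r$, $s$,
$k$ or the configuration.

Polarising \eqref{dirac} between $\phi$ and $v\phi$, for a real function
$v$, gives
\begin{equation}\label{polar}
\int v|\nabla\phi|^2+\tfrac12\la dv,d|\phi|^2\ra-2v\la F^+,\mu\ra
=\int\la D_A\phi,D_A(v\phi)\ra-v\Ric(\phi,\phi).
\end{equation}

\begin{lemma}\label{sup}
The inequalities \eqref{approx} imply $\sup|\phi|\leq C(\|\phi\|+r+1)$.
\end{lemma}

\begin{proof}
We have $-\la F^+,\mu\ra\geq|\mu|^2-C(r+1)|\mu|\geq-C(r+1)^2$. So
\eqref{polar}, for $v\geq0$, shows that $u=|\phi|^2$ satisfies weakly
\[
(\Delta+1)u\leq C\bigl(u+(r+1)^2\bigr)+d^*V,\qquad |V|\leq C(u+1).
\]
The operator $(\Delta+1)^{-1}$ preserves order and maps $L^6$ and $d^*L^6$
boundedly to $C^0$. Hence $\sup u\leq C(\|u\|_{L^6}+(r+1)^2)$. The claim
follows from $\|u\|_{L^6}\leq(\sup u)^{5/6}\|\phi\|^{1/3}$.
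\end{proof}

\begin{prop}\label{gap}
Given $C_0$ and $\Lambda>0$, there is $r_1$ with the following property. If
$r\geq r_1$ and a configuration satisfies \eqref{approx} and
$\|\phi\|\leq\Lambda r$, then $\|\phi\|<\Lambda r$ and
$\phi'\wedge\phi''\not\equiv0$.
\end{prop}

\begin{proof}
Constants may now depend on $\Lambda$, and $r\geq1$. Put
$E=\la iF,\omega\ra$. As $\omega$ is closed,
\begin{equation}\label{flux}
\int\tr E=2\pi K\cdot[\omega].
\end{equation}
We shall show that a large $\phi$ makes this integral too large.

From \eqref{approx} we get
\begin{equation}\label{sign}
-2\la F^+,\mu\ra=-2\la F^+,\nu\ra-2r\tr E\geq|\nu|^2-C-2r\tr E .
\end{equation}
So \eqref{dirac} and \eqref{flux} give
\begin{equation}\label{energy}
\|\nabla\phi\|^2+\|\nu\|^2\leq C(\|\phi\|^2+r).
\end{equation}
Together with Lemma \ref{sup}, this bounds $\sup|\phi|$, $\|\nabla\phi\|$
and $\|\mu\|$ by $Cr$.

Let $\ell=r^{2/3}$ and $v=\ell(\ell^2+|\phi|^2)^{-1/2}$. Then
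$|dv|\,|\phi|\leq v|\nabla\phi|$ and $v|\phi|\leq\ell$. Hence the first two
terms in \eqref{polar} have a non-negative sum, and the right-hand side is
at most $C\ell r$. By \eqref{sign},
\begin{equation}\label{low}
\int v\tr E\geq-C\ell .
\end{equation}

Next let $w=(1-v)/|\phi|^2$, a smooth function of $|\phi|^2$. It satisfies
$0\leq w\leq C\ell^{-2}$ and $|dw|\,|\phi|\leq C\ell^{-2}|\nabla\phi|$. Apply
Stokes' theorem to the $3$-form
$w\operatorname{Im}\la\nabla\phi,\phi\ra\wedge\omega$. The term containing
$F$ is $w\tr(EH)$, so
\begin{equation}\label{weighted}
\Bigl|\int w\tr(EH)\Bigr|\leq C\ell^{-2}\bigl(\|\nabla\phi\|^2+\|\phi\|^2\bigr)
\leq Cr^2\ell^{-2}.
\end{equation}
By \eqref{approx},
\[
E-\tfrac{s}{1+2s}(\tr E)1=\kappa_s^{-1}E=r|\omega|^2-m+O(1).
\]
Multiply by $\adj H$, take the trace and use Lemma \ref{algebra}:
\[
\tfrac{1+s}{1+2s}\,|\phi|^2\tr E\geq\tr(EH)+(r|\omega|^2-C)|\phi|^2-C|\mu|^2 .
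\]
Multiplying by $w$ and integrating, we obtain from \eqref{weighted}
\begin{equation}\label{high}
\tfrac{1+s}{1+2s}\int(1-v)\tr E\geq r\int(1-v)|\omega|^2-Cr^2\ell^{-2}.
\end{equation}

Now \eqref{flux}, \eqref{low} and \eqref{high} give
$r\int(1-v)|\omega|^2\leq Cr^{2/3}$. Since $\ell\leq r$ and
$|\phi|\leq Cr$, we have $|\phi|^2\leq Cr^2(1-v)$. Therefore
\[
\int|\omega|^2|\phi|^2\leq Cr^{5/3}.
\]
As $|\phi|\leq Cr$ and $\omega\neq0$ almost everywhere, it follows that
$\|\phi\|=o(r)$, uniformly as $r\to\infty$. This proves the first claim, and
by \eqref{energy} also $\|\nu\|=o(r)$.

If $\phi'\wedge\phi''\equiv0$, then by Lemma \ref{algebra} the endomorphism
$\la i\nu,\omega\ra=m-r|\omega|^2$ has everywhere an eigenvalue at most
$-r|\omega|^2$. This gives $\|\nu\|\geq r\|\omega\|$, which is impossible
for large $r$.
\end{proof}

\section{Construction of the moduli spaces.}

\subsection{Holonomy perturbations.}

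Call a configuration \emph{irreducible} if the parallel transports of the
values of $\phi$ along smooth paths span $W$. Such a configuration has
trivial stabiliser, and the irreducible configurations modulo gauge form a
Banach manifold. If $\phi'\wedge\phi''\not\equiv0$, the configuration is
irreducible.

We use perturbations which are bounded in $L^\infty$, following an idea of
Kronheimer \cite{kr}. Let $\gamma_\theta$, $0\leq\theta\leq1$, be an isotopy
of $X$ starting at the identity, and let $\xi$ be a smooth section of the
dual of $S'_+$. Let $\psi_0(x)\in W_x$ be the parallel transport of
$\xi(\phi')$ from $\gamma_1(x)$ back along the path $\gamma_\theta(x)$. We
call
\[
\psi=\psi_0\,(1+|\psi_0|^2)^{-1/2}
\]
a \emph{probe of the first type}. Probes of the second type are made from
$\phi''$ in the same way.

For probes $\psi,\tilde\psi$ and $c\in\mathbb{C}$, the \emph{elementary
perturbations} $\pp=(\pp_1,\pp_2)$ are
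\[
\bigl(\tau\otimes(c\,\psi\tilde\psi^*-\bar c\,\tilde\psi\psi^*),\ 0\bigr)
\qquad\text{and}\qquad(0,\ c\,\rho\otimes\psi).
\]
Here $\tau$ is a smooth real self-dual form and $\rho$ is a smooth section
of $S'_-$ or $S''_-$. The \emph{elementary functions} are the integrals
$\int\varrho\,\tilde\psi^*\psi$, with $\varrho$ a smooth function.

A \emph{perturbation} is a sum of elementary perturbations, whose
coefficients $c$ may be polynomials in elementary functions and their
conjugates. We take the data from a countable dense set, and allow infinite
sums with rapidly decreasing coefficients, so that perturbations form Banach
spaces as usual. They have the following properties.

\begin{itemize}
\item[(P1)] They are gauge equivariant and uniformly bounded in $L^\infty$.
They depend smoothly on the configuration in the $C^0$ topology, so their
derivatives $L^5_1\to L^5$ are compact.
\item[(P2)] Suppose a sequence of configurations converges locally uniformly
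outside a finite set. Then the perturbations converge in $L^5$ and the
elementary functions converge. Indeed, for almost every $x$ the path
$\gamma_\theta(x)$ misses the finite set, and probes are bounded.
\item[(P3)] At an irreducible configuration, the values of the elementary
perturbations span a dense subspace of the $L^5$ sections of
$(\Lambda^+\otimes\mathfrak{u}(W))\oplus((S'_-\oplus S''_-)\otimes W)$.
Indeed, every smooth path is the track of a point under an isotopy, so near
each point two probes form a frame of $W$.
\item[(P4)] Elementary functions separate gauge classes of irreducible
configurations, also on different bundles. Indeed, they determine the
pointwise inner products of all probes, and these determine the bundle, the
parallel transport and $\phi$.
\end{itemize}

\subsection{The equations.}

The operator $D_A$ is, up to a constant factor, the Dirac operator twisted
by $S^-\otimes W$. Replace the Levi-Civita connection on this factor $S^-$
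by one which preserves its splitting. The result is an operator $D^0_A$,
which differs from $D_A$ by a fixed term of order zero. It is the direct sum
of Dirac operators on $S'_+\otimes W$ and $S''_+\otimes W$.

For $t\in[0,2]$ we consider the equations
\begin{equation}\label{eq}
F^++\kappa_s\bigl(\mu(\phi)+i(r\omega+\eta)1+\pp_1\bigr)=0,\qquad
sD^f_A\phi+(1-s)D^0_A\phi+\pp_2=0,
\end{equation}
where
\[
(r,s)=(tr_0,1)\ \text{ for }t\leq1,\qquad
(r,s)=(r_0,2-t)\ \text{ for }t\geq1 .
\]
Here $\eta$ is a smooth self-dual form. We call $\eta$ and $\pp$
\emph{small} if their sup norms are less than $\varepsilon$. The constants
and $\eta$ are chosen in the following order.

\begin{enumerate}
\item For $t\leq1$ and small $\eta$ and $\pp$, Proposition \ref{apriori}
gives $\|\phi\|+\|F\|\leq C_1(r+\varepsilon)$ for every solution. We have
$0<c_2(W_0)\leq C\|F\|^2$ by Chern--Weil theory. So we can fix
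$\varepsilon<1$ such that \emph{there is no solution on $W_0$ at $t=0$}.
\item All solutions satisfy \eqref{approx} with a constant $C_0$ independent
of $r_0$. Choose $r_0\geq1$ so large that Proposition \ref{gap} applies with
$\Lambda=2C_1$, and put $R=2C_1r_0$. We shall enlarge $r_0$ once more in
Section \ref{fixed}.
\item Let $\Gamma$ be the projection of $H^2(X;\mathbb{Z})$ to the space of
harmonic self-dual forms. It is countable and $b^+>1$. So for a generic
small $\eta$, the harmonic part of $3(r\omega+\eta)/\pi$ lies outside
$\Gamma$ for every real $r$. We fix such an $\eta$.
\end{enumerate}

At $t=2$ we also admit large perturbations of one kind. A \emph{cut-off}
$\zeta$ is a bounded smooth function of $\|\phi\|^2$ and
$\|\phi'\wedge\phi''\|^2$ which vanishes if $\|\phi\|\geq R$ or
$\phi'\wedge\phi''\equiv0$. We may add to a small perturbation the product
of a cut-off with an arbitrary perturbation.

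Let $\MM_k$ be the space of gauge classes of solutions of \eqref{eq} on
$W_k$ with $\|\phi\|\leq R$.

\begin{lemma}\label{interior}
Every point of $\MM_k$ is irreducible and has $\|\phi\|<R$. For $t\geq1$ it
also has $\phi'\wedge\phi''\not\equiv0$.
\end{lemma}

\begin{proof}
For $t\geq1$ this is Proposition \ref{gap}, since cut-offs vanish on any
potential counterexample. For $t\leq1$ the bound on $\phi$ follows from the
choice of $R$.

Suppose a solution with $t\leq1$ is not irreducible, and write
$\eta_r=r\omega+\eta$. If $\phi=0$, then $\tr F^+=-6i\eta_r$. Otherwise
$W=L_1\oplus L_2$ is a parallel splitting, with $\phi$ and all probes in
$L_1$. Then $\xi=\mu+\pp_1$ takes values in $\mathfrak{u}(L_1)$, and the
first equation reads
\[
F_{L_1}^+=-2\xi-3i\eta_r,\qquad F_{L_2}^+=-\xi-3i\eta_r .
\]
Hence $2F_{L_2}^+-F_{L_1}^+=-3i\eta_r$. In both cases the harmonic part of
$3\eta_r/\pi$ lies in $\Gamma$, contrary to the choice of $\eta$.
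\end{proof}

\subsection{Compactness and index.}

\begin{prop}\label{compact}
Let $t$ and $\pp$ vary in a compact set. Then only finitely many $\MM_k$ are
non-empty. Every sequence in $\MM_k$ has a subsequence which converges, up
to gauge and outside a finite set, to a point of some $\MM_l$ with
$l\geq k$. If $l=k$, it converges in $L^5_1$ on all of $X$.
\end{prop}

\begin{proof}
By Lemma \ref{sup} and \eqref{eq}, the forms $\phi$, $F^+$ and $D_A\phi$ are
uniformly bounded. The identity
\begin{equation}\label{charge}
\|F^-\|^2-\|F^+\|^2=8\pi^2\bigl(c_2(W_k)-K^2/2\bigr)
\end{equation}
then bounds both $k$ and $\|F\|$.

We follow the usual argument \cite[\S4.4]{dk}, \cite{kr}. After passing to a
subsequence, $|F|^2$ concentrates on a finite set $\Sigma$. On small balls
outside $\Sigma$ we use Uhlenbeck's Coulomb gauges \cite{uh82}. There the
bounds on $F^+$, $\phi$ and $D_A\phi$ give $L^5_1$ bounds for $A$ and
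$\phi$. Patching the gauges, we obtain a limit on $X\setminus\Sigma$, with
weak convergence in $L^5_{1,\mathrm{loc}}$.

The limit connection has curvature in $L^2$, so it extends over $\Sigma$ as
an $L^2_1$ connection on some bundle \cite{uh85}. Since $F^+$ is bounded, it
is of class $L^5_1$ in Coulomb gauge. The bounded form $\phi$ extends as a
weak solution, hence also in $L^5_1$. By (P2) the limit solves \eqref{eq}.

The first Chern class is unchanged. The forms $F^+$ converge in $L^2$, so by
\eqref{charge} the second Chern number drops exactly when
$\Sigma\neq\emptyset$. If $\Sigma=\emptyset$, the elliptic estimate in
Coulomb gauge relative to the limit gives strong convergence.
\end{proof}

We give $\bigsqcup_k\MM_k$ the topology of this convergence, without
recording the set $\Sigma$. By (P2) and (P4) it is a compact metrisable
space. Each $\MM_k$ inherits its usual topology, and
$\bigsqcup_{l\geq k}\MM_l$ is closed.

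Modulo compact operators, the linearisation of \eqref{eq} on a gauge slice
is the sum of $d_A^*\oplus d_A^+$ on $\mathfrak{u}(W)$ and $D_A$. By the
index theorem, their real indices are
\[
8c_2-2c_1^2-2(\chi+\sigma)\qquad\text{and}\qquad2c_1^2-4c_2-2(\chi-\sigma),
\]
where $c_i=c_i(W)$. So the expected dimension of $\MM_k$ is
\begin{equation}\label{index}
4\bigl(c_2(W_k)-\chi\bigr)=4(d-k).
\end{equation}
The determinant line of the first operator is orientable \cite{do}, and the
second is complex linear. We fix an orientation over $W_0$.

\section{Counting solutions.}\label{count}

\subsection{The count without symmetry.}

\begin{prop}\label{zero}
Suppose $d=0$. Take any perturbation at $t=2$ for which $\MM_0$ is regular
and all other $\MM_k$ are empty. Then the signed number of points of $\MM_0$
is zero.
\end{prop}

\begin{proof}
First deform the perturbation linearly to a small one, and then let $t$
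decrease to $0$. By Lemma \ref{interior}, (P3) and the Sard--Smale theorem,
a generic small change of this path, fixed at its starting point, makes all
parametrised moduli spaces regular. By \eqref{index} they have dimension
$1-4k$, so they are empty for $k\geq1$. By Proposition \ref{compact} and
Lemma \ref{interior}, the one with $k=0$ is a compact oriented $1$-manifold
with boundary only over the ends of the path. There are no solutions at
$t=0$.
\end{proof}

It remains to show that $d=0$ and that this number is not zero. From now on
$t=2$.

\subsection{The fixed points.}\label{fixed}

For $\pp=0$, the equations \eqref{eq} are equivariant for the circle action
\[
\lambda\cdot(A,\phi',\phi'')=(A,\lambda\phi',\phi'').
\]
Every elementary perturbation has weight $0$ or $\pm1$. This means that it
becomes equivariant if the circle acts on its coefficient $c$ with that
weight.

Suppose that $\lambda\neq1$ fixes the gauge class of a configuration with
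$\phi'\wedge\phi''\not\equiv0$. Then some parallel gauge transformation
multiplies $\phi'$ by $\lambda$ and fixes $\phi''$. Its eigenspaces give a
parallel splitting $W=L'\oplus L''$, with $\phi'$ in $L'$ and $\phi''$ in
$L''$. In particular the class is fixed by the whole circle, and the action
is free elsewhere. We say that such a fixed point has \emph{type}
\[
a=y+2c_1(L').
\]
The spin$^c$ structures of $\phi'$ and $\phi''$ are then $a$ and $2K-a$.
Fixed points of type $K$ lie on $W_0$.

On fixed points, \eqref{eq} with $\pp=0$ separates into the equations
\[
F_{L'}^++\mu(\phi')+i(r_0\omega+\eta)=0,\qquad D^0_A\phi'=0,
\]
and the same equations for $(L'',\phi'')$. After rescaling the spinors,
these are perturbed Seiberg--Witten equations. Their solutions satisfy
$|\phi|^2\leq C(r_0+1)$ for every $a$, by the maximum principle. We take
$r_0$ so large that this implies $\|\phi\|<R$. The choice of $\eta$ excludes
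reducible solutions, and we may assume that it makes all these moduli spaces
regular. So for each type $a$ occurring on some $W_k$, the fixed solutions
form
\[
Y_a=M_a\times M_{2K-a}.
\]
Only finitely many $Y_a$ are non-empty, because $\|F\|$ is bounded.

Let $\BB_a$ be the space of gauge classes of fixed configurations of type
$a$ with $\|\phi\|<R$ and $\phi'\wedge\phi''\not\equiv0$. The last condition
removes a set of infinite codimension. So $\BB_a$ is weakly equivalent to
the product $\mathbb{CP}^\infty\times\mathbb{CP}^\infty$ of the two
Seiberg--Witten configuration spaces. If $a\neq K$, then $a$ and $2K-a$
cannot both be basic, because $K$ is a vertex. Hence
\begin{equation}\label{null}
[Y_a]=0\ \text{ in }H_*(\BB_a;\mathbb{Q})\qquad\text{for }a\neq K .
\end{equation}
We now realise these null-homologies inside a space of solutions.

\begin{lemma}\label{bound}
There are a finite-dimensional space $P_0$ of perturbations of weight zero,
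multiplied by a cut-off, and an open ball $B_0\subset P_0$ about $0$, with
the following property. For every $a\neq K$, the cycle $\{0\}\times Y_a$
bounds rationally in
\[
\{(\pp,x)\in B_0\times\BB_a:\ x\text{ solves \eqref{eq} with perturbation }\pp\}.
\]
\end{lemma}

\begin{proof}
By \eqref{null}, $Y_a$ bounds a singular chain in a compact set
$C\subset\BB_a$. Choose a cut-off $\zeta$ which equals $1$ near these
finitely many compact sets. Choose finitely many probes such that, for each
configuration near $C$, the probes of either type have no common zero on
$X$.

Consider the sums of terms $(\zeta\,i\tau\otimes\psi\psi^*,0)$ and
$(0,\zeta\rho\otimes\psi)$, where $\psi$ is one of these probes, $\rho$ has
the same type as $\psi$, and the coefficients $\tau,\rho$ lie in $L^5$. They
are parametrised by a Banach space $P$ and have weight zero. At every
configuration near $C$, the space $P$ maps onto the target of the two
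Seiberg--Witten equations. The pairs $(\pp,x)$ solving \eqref{eq} therefore
form an affine bundle $\mathcal{N}$ over a neighbourhood of $C$. We lift $C$
to $\mathcal{N}$ by a section $x\mapsto(\pp(x),x)$ with $\pp(x)=0$ on $Y_a$.

The projection $\Pi:\mathcal{N}\to P$ is Fredholm. Choose a
finite-dimensional space $V\subset P$ of smooth coefficients which is
transverse to $\Pi$ along the lift. Then $\mathcal{N}\to P/V$ is a
submersion near the lift. Approximate $\pp(x)$, uniformly on $C$, by a
continuous function $\tilde\pp(x)$ which vanishes on $Y_a$ and takes values
in a finite-dimensional space $P_0\supset V$ of smooth coefficients. If the
approximation is close enough, the segments from $\pp(x)$ to $\tilde\pp(x)$
in $P/V$ lift to $\mathcal{N}$, continuously in $x$. This moves the chain
into $\Pi^{-1}(P_0)$ and fixes its boundary.

Finally, take the sum of these spaces over all $a$, and a ball large enough
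to contain the images of the chains.
\end{proof}

\subsection{An equivariant family.}

The fixed solutions over $\overline{B_0}$ form a compact set, with finitely
many types, since abelian connections do not bubble. By (P3) there is a
finite-dimensional space $P_1$ of sums of elementary perturbations, with a
linear circle action, whose values span the cokernel of the linearisation at
each of them. Let $B_1\subset P_1$ be a small invariant ball and put
$B=B_0\times B_1$. The equations with parameter in $B$ are equivariant, and
they are regular at all fixed pairs of a parameter and a solution.

To obtain regularity at the other points, let $w$ run through the following
functions of weight one:
\begin{itemize}
\item the linear coordinates of weight one on $P_1$;
\item the elementary functions $\int\varrho\,\tilde\psi^*\psi$, with $\psi$
of the first type and $\tilde\psi$ of the second.
\end{itemize}
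These vanish simultaneously exactly at the fixed pairs. Indeed, if all
functions of the second kind vanish, then the transports of $\phi'$ and
$\phi''$ span orthogonal parallel lines.

Multiplying the coefficient of an elementary perturbation by $w$, $\bar w$
or $|w|^2$, according to its weight, makes it equivariant. The resulting
perturbations vanish at the fixed pairs. By (P3), their values span a dense
subspace at every other pair. We add a generic small sum of them. By the
Sard--Smale theorem the equations become regular at the free points. At the
fixed points the equations are unchanged and remain regular.

Let $Z_k$ be the resulting space of pairs of a parameter in $B$ and a point
of $\MM_k$, and let $Z=\bigsqcup_kZ_k$. We have shown the following.

\begin{itemize}
\item $Z$ is locally compact and metrisable, and the projection $Z\to B$ is
proper and equivariant.
\item $Z_k$ is a manifold of dimension $\dim B+4(d-k)$. The open subset
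$Z_0$ is oriented.
\item The circle acts freely outside a finite disjoint union of open and
closed pieces $N_a$ of the fixed set, one for each type. Each $N_a$ is an
oriented manifold contained in a single $Z_k$, and $N_K\subset Z_0$.
\item The map $N_a\to B^{S^1}$ is proper, with regular fibre $Y_a$ over $0$.
By Lemma \ref{bound}, this fibre bounds rationally in $N_a$ if $a\neq K$.
\end{itemize}

\subsection{Localisation.}

We use \v{C}ech cohomology with compact supports and rational coefficients,
and write $H^*(BS^1)=\mathbb{Q}[z]$. The closed set $Z\setminus Z_0$ is a
finite union of manifolds, so its covering dimension is at most
$\dim Z_0-4$. Hence $Z$ and $Z_0$ have the same cohomology in degree
$\dim Z_0$, and integration over $Z_0$ is defined on the cohomology of $Z$.
The same holds for the finite-dimensional approximations
$S^{2l+1}\times_{S^1}Z$ of the Borel construction. We obtain a
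$\mathbb{Q}[z]$-linear map
\[
\int_Z:H^*_{c,S^1}(Z)\longrightarrow\mathbb{Q}[z]
\]
which lowers degrees by $\dim Z_0$.

The equivariant cohomology of the free part is that of its quotient, so it
vanishes in high degrees. By the long exact sequence, restriction to the
fixed set becomes an isomorphism after inverting $z$. Consequently
\begin{equation}\label{loc}
\int_Z\xi=\sum_aI_a(\xi|_{N_a})
\end{equation}
for certain $\mathbb{Q}[z,z^{-1}]$-linear functionals $I_a$. We shall not
need to know $I_a$ for $a\neq K$. Near $N_K$ the space $Z$ is a manifold, so
$I_K$ is integration over $N_K$ against the inverse of the equivariant Euler
class of the normal bundle \cite{ab}.

Let $U\in H^*_{c,S^1}(Z)$ be the pull-back of the equivariant Thom class of
$B$, and let $q$ be the complex dimension of the non-trivial part of the
representation $P_1$. Then $U|_{N_a}=\pm z^qU_a$, where
$U_a\in H_c^*(N_a)$ is Poincar\'e dual to $Y_a$. Therefore
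\begin{equation}\label{vanish}
U|_{N_a}=0\qquad\text{for }a\neq K .
\end{equation}

We need one more class. The connections induced on $\det W$ do not bubble:
in Coulomb gauge they converge uniformly on $X$. So the fibres of $\det W$
over a base point form an equivariant line bundle on $Z$. The circle acts on
its restriction to $N_K$ with constant weight, and we twist by a character
to make this weight zero. Let $h$ be its equivariant first Chern class. On
$Y_K=M_K\times M_K$ we have $h=\pm(h'+h'')$, where $h'$ and $h''$ are the
generators coming from the two factors.

\begin{prop}\label{square}
We have $d=0$ and $\int_ZU=\pm\SW(K)^2$.
\end{prop}

\begin{proof}
The normal bundle of $N_K$ in $Z_0$ has real rank $2q+2d$. Give it the
complex structure in which the circle acts with weight one. Its equivariant
Euler class is then $z^{q+d}$ plus terms of positive degree on $N_K$.

The normal part of the linearised equations is complex linear for this
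structure, and $\BB_K$ is connected. So the induced orientation of $Y_K$
agrees with the product orientation up to one overall sign.

The class $U_Kh^d$ already has top degree on $N_K$. Hence \eqref{loc} and
\eqref{vanish} give
\[
\int_ZU\,h^d=\pm z^{-d}\,\bigl\la(h'+h'')^d,[M_K\times M_K]\bigr\ra
=\pm\binom{d}{d/2}\SW(K)^2\,z^{-d}.
\]
The left-hand side is a polynomial in $z$ and $\SW(K)\neq0$. Therefore
$d=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{odd}]
Since $d=0$, we have $\dim Z_0=\dim B$, and the other $Z_k$ have smaller
dimension. By Sard's theorem we can choose a regular value of $Z_0\to B$
outside the closed image of $Z\setminus Z_0$. The number $\int_ZU$ does not
depend on the circle action, and it equals the signed number of points in
this fibre. It is zero by Proposition \ref{zero} and non-zero by Proposition
\ref{square}. This contradiction shows that $3\sigma<\chi$.
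\end{proof}

\section{Some final remarks.}

\subsection{Chern numbers and orientation.}

The absence of $1$-handles does not depend on the orientation. So let $X$
have no $1$-handles and $b^\pm>1$. If $3|\sigma|>\chi$, then Theorem
\ref{main} shows that the Seiberg--Witten invariants vanish for the
orientation of positive signature. This applies, for instance, to every
smooth structure without $1$-handles on the topological manifold underlying
a smooth surface of degree $n\geq4$ in $\mathbb{CP}^3$, since there
$\chi=n^3-4n^2+6n$ and $3\sigma=4n-n^3$.

\subsection{Lefschetz fibrations.}\label{sharp}

By \cite{ta94}, Theorem \ref{main} applies to symplectic manifolds without
$1$-handles. The inequality is automatic for those with $b^+=1$, since they
are simply connected. This has a consequence with no hypothesis on handles
or on the fundamental group.

\begin{prop}
A relatively minimal Lefschetz fibration $X\to S^2$ of genus $g\geq2$ with
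$N>0$ critical points satisfies $3\sigma(X)<N$.
\end{prop}

\begin{proof}
Some vanishing cycle is non-separating \cite{sm}. Form the fibre sum $Y$ of
$2g$ copies of $X$, glued so that the copies of this cycle form a chain of
length $2g$. The corresponding $2$-handles cancel the $1$-handles of
$\Sigma_g\times D^2$, and the rest of $Y$ consists of handles of index at
least two. The manifold $Y$ is symplectic \cite{gs}, with
$\sigma(Y)=2g\,\sigma(X)$ and $\chi(Y)=2gN+4-4g$. Now apply
$3\sigma(Y)\leq\chi(Y)$.
\end{proof}

The same cancellation shows that the constant $3$ is sharp, by a
construction of the kind used in \cite{ni}. Hirzebruch \cite{hi} found
surfaces $X_n$ with $c_2=n^7$ and $c_1^2=3n^7-4n^5$. They are covers of
degree $n^3$ of a blow-up of a fixed abelian surface, branched along $4n^2$
disjoint elliptic curves.

Pull back a general pencil in a fixed very ample class on the abelian
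surface, and blow up its $O(n^3)$ base points. This gives a fibration over
$\mathbb{CP}^1$ with reduced fibres of genus $g=O(n^5)$. Take its fibre sum
with the standard hyperelliptic Lefschetz fibration of genus $g$, which has
$8g+4$ critical points and a chain of $2g$ vanishing cycles. The result is
symplectic and has no $1$-handles. It satisfies $c_2=n^7+O(n^5)$ and
$c_1^2=3n^7+O(n^5)$.

\subsection{Manifolds with $1$-handles.}

Apart from simple connectivity, the hypothesis on handles entered only in
Lemma \ref{witten}. Whether it follows from simple connectivity is Problem
4.18 in Kirby's list \cite{ki}. By Theorem \ref{main}, a simply connected
counterexample to the conjecture of Fintushel and Stern, or to that of
Feehan and Leness, would give a negative answer to that problem.

For a general fundamental group, an estimate like Proposition \ref{apriori}
cannot be expected, since flat $\mathrm{PU}(2,1)$-connections may form
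unbounded families. To extend the theorem one would have to account for the
solutions which escape to infinity as $r$ decreases. We have not done this.

\end{document}
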